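\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=false]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\dist}{dist}

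\title{\bfseries Non-amenable graphs and infinite cycles\\ of the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We relate the amenability of a graph of bounded degree to the cycles of the interchange process. If the graph is non-amenable and the time $t$ is large, then a given vertex lies on a cycle of length $k$ with probability at most $e^{-ckt}$. The bound persists after composition with an arbitrary fixed permutation, and in this form it characterises non-amenability, in analogy with Kesten's criterion. In particular, there are infinitely many infinite cycles at every sufficiently large time. This proves T\'oth's conjecture for all non-amenable graphs of bounded degree, without any assumption of symmetry.

As an application of the method to finite graphs, we show that on every expander of bounded degree most vertices lie on macroscopic cycles after a time which does not depend on the size of the graph.
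\end{abstract}

\section{Introduction and statement of main results}

The interchange process, or random stirring, originates in Harris's construction of the symmetric exclusion process (\cite{Harris}). One puts a particle on each vertex of a graph and a Poisson clock of rate one on each edge. When a clock rings, the two particles at the ends of that edge change places, so that at time $t$ one sees a random permutation $\pi_t$ of the vertices. Interest in its cycles comes from T\'oth's representation of the quantum Heisenberg ferromagnet (\cite{Toth}). T\'oth conjectured that on $\Z^m$, $m\geq 3$, the permutation $\pi_t$ has infinite cycles for all large $t$, and the same is expected on transient graphs in general (cf.\ \cite{Angel,Hammond1}). Angel found infinite cycles on regular trees of degree at least five for a bounded range of times (\cite{Angel}). Hammond proved the conjecture for trees in which every vertex has at least two offspring (\cite{Hammond1}), and Elboim and Sly proved it for $\Z^m$ with $m \geq 5$ (\cite{ElboimSly}).

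Our purpose is to prove the conjecture for all non-amenable graphs of bounded degree. An infinite graph $G=(V,E)$ is called \emph{amenable} if
\[
\inf\left\{ |\partial F|/|F| : F\subset V,\ 0<|F|<\infty \right\}=0,
\]
where $\partial F$ is the set of edges with exactly one end in $F$. By Kesten's theorem (\cite{Kesten}) and its version for graphs (\cite{Dodziuk}), a graph of bounded degree is non-amenable precisely when the return probabilities of its random walk decay at a uniform exponential rate. Now the orbit $o,\pi_t(o),\pi_t^2(o),\ldots$ of a vertex is a walk on $G$, and the cycle of $o$ is finite exactly when this walk returns. Its increments are not independent, since every round uses the same clocks. Our first result says that Kesten's criterion holds for it nevertheless.

It is natural, and necessary for the proof, to allow a fixed permutation $\sigma$ of $V$ to act between the rounds. We therefore write $\phi:=\sigma\pi_t$, and we denote by $L(o)\in\{1,2,\ldots,\infty\}$ the length of the cycle of $\phi$ through $o$.

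\medskip
\noindent\textbf{Theorem A} (cf.\ Theorem \ref{theo:main})\textbf{.}
\textit{For an infinite connected graph $G$ of bounded degree, the following are equivalent.
\begin{enumerate}
\item $G$ is non-amenable.
\item There are $c,t_0>0$ such that, for all $t\geq t_0$, all permutations $\sigma$, all $o\in V$, all $k\geq1$ and all finite $Y\subset V$,
\[ \PP\left(L(o)\geq k,\ \phi^k(o)\in Y\right)\leq \sqrt{|Y|}\,e^{-ckt}. \]
In particular, $\PP(L(o)=k)\leq e^{-ckt}$.
\item For some $t>0$, we have $\limsup_{k\to\infty}\sup_{\sigma,o}\PP(L(o)=k)^{1/k}<1$.
\end{enumerate}}

The choice $\sigma=\id$ gives the conjecture, with additional information on the cycles.

\medskip
\noindent\textbf{Theorem B} (cf.\ Corollary \ref{cor:cycles})\textbf{.}
\textit{Let $G$ be a non-amenable connected graph of bounded degree. There are $c,t_0>0$ such that, for each $t\geq t_0$, the permutation $\pi_t$ almost surely has infinitely many infinite cycles. A given vertex $o$ lies on one of them with probability at least $1-2e^{-ct}$, and in this case $\liminf_k \dist(o,\pi_t^k(o))/k\geq ct$ almost surely.}

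\medskip
This covers every Cayley graph of a finitely generated non-amenable group. To our knowledge, the only non-amenable graphs on which infinite cycles were known to exist at all large times are trees.

The method is taken from the work of Jaerisch, Rocha and Stadlbauer on graph extensions of Markov maps (\cite{JRS}), which builds on \cite{Stadlbauer,Jaerisch}. They prove Kesten's criterion for dependent increments by singling out parts of the walk on which non-amenability forces a contraction in $\ell^2(V)$. All other parts act by bijections of $V$, hence by isometries, and the dependence is absorbed by a distortion estimate. Their theorem does not apply here, because the memory of our walk does not fade, but the scheme does. We single out one interval of time and absorb the stirring outside this interval into $\sigma$. The distortion is then exponential in the amount of \emph{contact} between different rounds of the orbit (Proposition \ref{prop:kesten}). The main new ingredient is Theorem \ref{theo:sparse}, which shows that some interval carries very little contact.

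That theorem also holds on finite graphs, where it leads to the following result. The spectral gap of a finite graph is the smallest positive eigenvalue of its combinatorial Laplacian.

\medskip
\noindent\textbf{Theorem C} (cf.\ Theorem \ref{theo:expander})\textbf{.}
\textit{For all $d\geq2$ and $\lambda,\eta>0$ there are $\alpha,t_0>0$ with the following property. On every connected graph with $n$ vertices, degrees at most $d$ and spectral gap at least $\lambda$, and for every $t\geq t_0$, the expected number of vertices on cycles of $\pi_t$ of length at most $\alpha n$ is at most $\eta n$.}

\medskip
Macroscopic cycles in bounded time were known for random regular graphs of large enough degree (\cite{Poudevigne}), while the comparison method of \cite{AlonKozma} needs a time of order $\log n$ on a general expander. The last section compares our results with earlier work and records what remains open.

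\section{Strands, contacts and amenability}

Throughout, $G=(V,E)$ is a connected simple graph, finite or countably infinite, with at least two vertices and with degrees at most $d$, where $d\geq2$. Let $\omega$ be a Poisson process on $E\times(0,\infty)$ of rate one on each edge. Its points are called \emph{links}. A particle which is at an end of $e$ just before the link $(e,s)$ crosses $e$ at time $s$. We write $\pi_{s,u}(x)$ for the position at time $u$ of the particle which is at $x$ at time $s$, and $\pi_t:=\pi_{0,t}$. As the degrees are bounded, almost surely no particle jumps infinitely often in a bounded interval, forwards or backwards in time. Hence the $\pi_{s,u}$ are permutations of $V$. Permutations are composed from right to left.

\subsection{Strands and contacts}

\begin{defn}
The strand of $x\in V$ is the path $s\mapsto\pi_s(x)$. The contact graph $\cC_t$ is the graph on $V$ in which $x$ and $y$ are joined if $\pi_s(x)$ and $\pi_s(y)$ are adjacent for some $s\in[0,t]$. For a finite set $D\subset V$, let $K_s(D)$ be the number of edges with both ends in $\pi_s(D)$. For an interval $I$, let $N_I(D)$ be the number of links $(e,s)$ with $s\in I$ and $e\subset\pi_s(D)$, and set
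\[ M_I(D):=N_I(D)+\int_I K_s(D)\,ds . \]
\end{defn}

The strands of $D$ form a Markov chain, in which each edge that meets $\pi_s(D)$ acts at rate one. They determine $M_I(D)$ and the subgraph of $\cC_t$ induced on $D$. We need two standard properties.

\begin{lemma}\label{lem:independence}
Let $t>0$, and consider strands up to time $t$.
\begin{enumerate}
\item Given the strands of a finite set $D$, the links $(e,s)$ with $s\leq t$ and $e\cap\pi_s(D)=\emptyset$ form a Poisson process of rate one on the set of these pairs.
\item Let $D_1,\ldots,D_p$ be disjoint finite sets, and let $F_i\geq0$ be a function of the strands of $D_i$. If $\mathcal{A}$ is the event that no edge of $\cC_t$ joins two different sets $D_i$, then
\[ \EE\left[\1_{\mathcal{A}}F_1\cdots F_p\right]\leq \EE[F_1]\cdots\EE[F_p]. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Take independent copies $\omega',\omega''$ of $\omega$ and move the particles of $D$ according to $\omega'$. Keep the links of $\omega'$ on the edges which meet the current positions of these particles, and the links of $\omega''$ on all other edges. This rule is predictable, so the result has the law of $\omega$, while the strands of $D$ depend on $\omega'$ only. This proves (i). For (ii), note that until two particles from different sets are adjacent, the strands of $D_1,\ldots,D_p$ have the same transition rates as $p$ independent chains. So the left hand side is unchanged if we replace them by such chains, and we may then drop $\1_{\mathcal{A}}$.
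\end{proof}

Now fix $t>0$, a permutation $\sigma$ and a vertex $o$, and set
\[ \phi:=\sigma\pi_t,\qquad x_i:=\phi^i(o),\qquad O_k:=\{x_0,\ldots,x_{k-1}\}. \]
Thus $|O_k|=k$ if and only if $L(o)\geq k$. We reveal the strands of $x_0,x_1,\ldots$ up to time $t$, one after the other. The point $x_i$ and the event $\{L(o)>i\}$ are determined by the strands of $x_0,\ldots,x_{i-1}$, which we call the \emph{earlier} strands. Apply Lemma \ref{lem:independence}(i) to each possible value of $O_i$. It shows that, on $\{L(o)>i\}$ and given the earlier strands, the strand of $x_i$ is a time-inhomogeneous Markov chain with two kinds of jumps.
\begin{itemize}
\item It makes a \emph{free jump}, at rate one, to each neighbour which is not occupied by an earlier strand.
\item It makes a \emph{forced jump} whenever an earlier strand jumps onto its position. It then moves to the vertex which that strand has left.
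\end{itemize}
A first consequence is a bound on degrees in the contact graph.

\begin{lemma}\label{lem:degree}
For $t\geq1$ and $k\geq1$,
\[ \PP\Big(L(o)\geq k,\ \sum_{x\in O_k}\deg_{\cC_t}(x)>13d^3tk\Big)\leq e^{-kt}. \]
\end{lemma}

\begin{proof}
Let $R$ be the number of links $(e,s)$, $s\leq t$, such that an end of $e$ is at distance at most one from $\pi_s(O_k)$. Each link for which $e$ meets $\pi_s(O_k)$ is a free jump of one of the $k$ strands, and each strand makes free jumps at rate at most $d$. Given the $k$ strands, the number of the other links counted by $R$ is Poisson with mean at most $d(d-1)kt$. Hence
\[ \EE\left[e^R;\,L(o)\geq k\right]\leq \exp\left((e-1)d^2kt\right)\leq \exp(2d^2kt), \]
and so $\PP(L(o)\geq k,\ R>3d^2kt)\leq e^{-kt}$.

At most $dk$ edges of $\cC_0$ meet $O_k$. Every further edge of $\cC_t$ which meets $O_k$ is created by a link counted by $R$, and one link creates at most $2d$ edges. So if $R\leq 3d^2kt$, the sum of the degrees is at most $2(dk+2dR)\leq 13d^3tk$.
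\end{proof}

\subsection{Amenability and the spectral gap}

Let $\Delta f(x):=\sum_{y\sim x}(f(x)-f(y))$ and $P_s:=e^{-s\Delta}$. Then $P_s$ is the transition operator of a single strand. Denote by $\lambda(G)$ the infimum of $\langle f,\Delta f\rangle/\|f\|_2^2$ over all non-zero $f\in\ell^2(V)$, where $f$ is required to have sum zero if $V$ is finite. An infinite graph of bounded degree is non-amenable if and only if $\lambda(G)>0$ (see \cite{Dodziuk}).

Whenever $\lambda$ appears below, we assume that $0<\lambda\leq\lambda(G)$. Note that $\lambda\leq 2d$. If $V$ is infinite, then $\|P_s\|\leq e^{-\lambda s}$ on $\ell^2(V)$. In both cases, reading $|D|/|V|$ as $0$ for infinite $V$, we have
\begin{equation}\label{eq:heat}
\|P_s\1_D\|_2^2\leq |D|\left(e^{-2\lambda s}+|D|/|V|\right)
\end{equation}
for every finite set $D$. We also use Liggett's correlation inequality for the symmetric exclusion process (\cite[Chapter VIII, Theorem 1.1 and Proposition 1.7]{Liggett}). It states that, for all finite $D,S\subset V$ and $s\geq0$,
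\begin{equation}\label{eq:liggett}
\PP\left(S\subset\pi_s(D)\right)\leq\prod_{x\in S}P_s\1_D(x).
\end{equation}

\section{Spectral radius for orbits with few contacts}

In this section, we dominate each round of the orbit by a fixed operator of small norm, at a cost which depends only on its contacts with earlier rounds.

\begin{proposition}\label{prop:kesten}
Assume that $V$ is infinite. Let $T>0$ and $\phi=\sigma\pi_T$. Then, for all $o\in V$, $k\geq1$ and finite $Y\subset V$,
\[
\EE\left[(1+d)^{-M_{(0,T]}(O_k)};\ L(o)\geq k,\ \phi^k(o)\in Y\right]\leq\sqrt{|Y|}\,\left((1+d)e^{-\lambda T}\right)^k .
\]
\end{proposition}

\begin{proof}
\textsc{Step 1: A Harnack inequality.} The operator $(1+\Delta)^{-1}=\int_0^\infty e^{-s}P_s\,ds$ preserves positivity and has norm at most one on $\ell^2(V)$ and on $\ell^\infty(V)$. For a bounded function $f\geq0$ and $0\leq s\leq T$, set
\[ h_s:=(1+d)(1+\Delta)^{-1}P_{T-s}f . \]
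Then $h_s\geq0$, $\partial_sh_s=\Delta h_s$ and
\[ (1+\deg_G(x))\,h_s(x)=(1+d)P_{T-s}f(x)+\sum_{y\sim x}h_s(y). \]
It follows that $h_T\geq f$, and that $h_s(y)\leq(1+d)h_s(x)$ whenever $y\sim x$.

\medskip
\noindent\textsc{Step 2: One round.} Condition on the strands of $x_0,\ldots,x_{i-1}$ and assume that $L(o)>i$. Let $X_s:=\pi_s(x_i)$. Let $N_i(s)$ be the number of forced jumps of $X$ up to time $s$, and let $a_i(s)$ be the number of earlier strands adjacent to $X_s$ at time $s$. Set
\[ W_i(s):=(1+d)^{-N_i(s)}\exp\Big(-\int_0^sa_i(v)\,dv\Big). \]
We claim that $W_i(s)h_s(X_s)$ is a supermartingale. By Step 1, it does not increase at a forced jump. Between forced jumps, and at the position $X_s=x$, the drift of $h_s(X_s)$ is
\[
\Delta h_s(x)+\sum_{\substack{y\sim x\\ y\text{ unoccupied}}}\big(h_s(y)-h_s(x)\big)
=\sum_{\substack{y\sim x\\ y\text{ occupied}}}\big(h_s(x)-h_s(y)\big)\leq a_i(s)h_s(x),
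\]
where ``occupied'' refers to the earlier strands. This proves the claim, as $h$ and the rates of the free jumps are bounded. Now take $f=g\circ\sigma$, where $g\geq0$ is bounded. Since $x_{i+1}=\sigma(X_T)$ and $h_T\geq f$, we obtain
\begin{equation}\label{eq:one-round}
\EE\left[W_i(T)\,g(x_{i+1})\mid\text{earlier strands}\right]\leq\cL g(x_i),\qquad \cL g:=(1+d)(1+\Delta)^{-1}P_T(g\circ\sigma).
\end{equation}

\noindent\textsc{Step 3: Iteration.} The map $g\mapsto g\circ\sigma$ is an isometry of $\ell^2(V)$, so $\|\cL\|\leq(1+d)e^{-\lambda T}$. Applying \eqref{eq:one-round} for $i=k-1,\ldots,0$ gives
\[
\EE\Big[\1_Y(x_k)\prod_{i<k}W_i(T);\ L(o)\geq k\Big]\leq\cL^k\1_Y(o)\leq\|\cL\|^k\sqrt{|Y|}.
\]
On $\{L(o)\geq k\}$, we have $\sum_{i<k}N_i(T)=N_{(0,T]}(O_k)$ and $\sum_{i<k}a_i(s)=K_s(O_k)$. As $1+d>e$, the product of the $W_i(T)$ is at least $(1+d)^{-M_{(0,T]}(O_k)}$.
\end{proof}

\section{Spectral gap and the sparseness of orbits}

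We now allow $V$ to be finite, and we set
\[ \theta:=\frac{\lambda}{12d}\leq\frac16,\qquad C:=2e^8d^5 . \]
Conditions of the form $k\leq e^{-2\lambda T}|V|$ are void if $V$ is infinite. We first show that a fixed set of particles disperses.

\begin{lemma}\label{lem:fixed-set}
If $T>0$ and $D\subset V$ is finite with $|D|\leq e^{-2\lambda T}|V|$, then
\[ \EE\exp\left(2\theta M_{(T,2T]}(D)\right)\leq e^{|D|/2}. \]
\end{lemma}

\begin{proof}
Let $s\geq T$ and $\rho:=P_s\1_D$. By \eqref{eq:heat}, $e^{2\lambda T}\|\rho\|_2^2\leq2|D|$. For a matching $\cM\subset E$, let $K^{\cM}$ be the number of its edges with both ends in $\pi_s(D)$. Expanding the product below and using \eqref{eq:liggett}, we get
\begin{align*}
\EE\, e^{2\lambda TK^{\cM}}
&=\EE\prod_{\{x,y\}\in\cM}\left(1+(e^{2\lambda T}-1)\1_{\{x,y\in\pi_s(D)\}}\right)\\
&\leq\prod_{\{x,y\}\in\cM}\left(1+e^{2\lambda T}\rho(x)\rho(y)\right)
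\leq\exp\left(\tfrac12e^{2\lambda T}\|\rho\|_2^2\right)\leq e^{|D|}.
\end{align*}
A greedy colouring partitions $E$ into $2d$ matchings, some of which may be empty. So H\"older's inequality gives $\EE\exp(\lambda TK_s(D)/d)\leq e^{|D|}$. Set $H:=\int_T^{2T}K_s(D)\,ds$. By Jensen's inequality for the time average, $\EE\, e^{12\theta H}=\EE\, e^{\lambda H/d}\leq e^{|D|}$.

The links counted by $N:=N_{(T,2T]}(D)$ occur at rate $K_s(D)$. Hence
\[ \EE\exp\left(4\theta N-(e^{4\theta}-1)H\right)\leq1. \]
As $e^{4\theta}-1\leq8\theta$, the Cauchy--Schwarz inequality implies that $\EE\, e^{2\theta(N+H)}\leq(\EE\, e^{12\theta H})^{1/2}\leq e^{|D|/2}$.
\end{proof}

The set $O_k$ is not fixed. It depends on the very links that move it, and the number of its likely values is exponential in $kT$, so a direct union bound is too expensive. The next proposition shows that this cost only has to be paid for those contacts which merge components of an auxiliary graph $\cH$. Later, $\cH$ will record the contacts made in the past. We write $\comp(\cH,D)$ for the number of components of the subgraph of $\cH$ induced on $D$.

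\begin{proposition}\label{prop:window}
Let $T>0$, $\Lambda\geq d$ and $\phi=\sigma\pi_{2T}$, and let $\cH$ be a fixed locally finite graph on $V$. For $o\in V$ and $1\leq k\leq e^{-2\lambda T}|V|$, set
\[ \iota:=\comp(\cH,O_k)-\comp(\cH\cup\cC_{2T},O_k). \]
Then
\[
\EE\Big[\exp\Big(\theta M_{(T,2T]}(O_k)-CT\iota-\frac1\Lambda\sum_{x\in O_k}\deg_{\cH}(x)\Big);\ L(o)\geq k\Big]\leq(C\Lambda)^k .
\]
\end{proposition}

\begin{proof}
For a non-empty set $D$ with $|D|\leq k$, write $q(D):=\comp(\cH,D)$. Let $\mathcal{B}(D)$ be the event that $\comp(\cH\cup\cC_{2T},D)=1$, and define
\[
F(D):=\1_{\mathcal{B}(D)}\exp\Big(\theta M_{(T,2T]}(D)-CT(q(D)-1)-\frac1\Lambda\sum_{x\in D}\deg_{\cH}(x)\Big).
\]
This is a function of the strands of $D$ up to time $2T$.

\medskip
\noindent\textsc{Step 1: The weight of one set.} Let $\ell(D)$ be the least cardinality of a set $S\subset V\setminus D$ such that $D\cup S$ is connected by the edges of $G$ inside $D\cup S$ together with the edges of $\cH$ inside $D$. We show that
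\begin{equation}\label{eq:weight}
\EE F(D)\leq2^{|D|}\,(e^2d)^{-\ell(D)}\exp\Big(-\frac1\Lambda\sum_{x\in D}\deg_{\cH}(x)\Big).
\end{equation}
For $J\subset D$, let $R(J)$ be the total number of jumps of the strands of $J$ up to time $2T$. On $\mathcal{B}(D)$, some $q(D)-1$ edges of $\cC_{2T}$ inside $D$ connect the $\cH$-components of $D$. Let $J$ be the set of their ends, and let $S$ be the set of vertices outside $D$ which are visited by the strands of $J$. The range of each strand is connected in $G$, and the ranges of two strands in contact contain adjacent vertices. So $S$ is admissible in the definition of $\ell(D)$, and $\ell(D)\leq|S|\leq R(J)$.

For a fixed $J$, the strands of $J$ make transitions at total rate at most $d|J|$, and each transition accounts for at most two jumps. With $b:=e^4d^2$, this gives $\EE\, b^{R(J)}\leq\exp(2Td|J|b^2)$. We apply Markov's inequality and sum over all $J\subset D$ with $|J|\leq2(q(D)-1)$ to obtain
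\[
\PP(\mathcal{B}(D))\leq2^{|D|}\,b^{-\ell(D)}\exp\left(4db^2T(q(D)-1)\right).
\]
Now \eqref{eq:weight} follows from the Cauchy--Schwarz inequality and Lemma \ref{lem:fixed-set}, because $C=2db^2$ and $\sqrt2\,e^{1/4}\leq2$.

\medskip
\noindent\textsc{Step 2: The sum over all sets containing a given vertex.} Set $z:=(2e^2\Lambda)^{-1}$. We show that, for each $x\in V$,
\begin{equation}\label{eq:rooted-sum}
\sum_{D\ni x,\ |D|\leq k}z^{|D|}\,\EE F(D)\leq1 .
\end{equation}
We use a tree recursion of the kind familiar from cluster expansions (cf.\ \cite{KoteckyPreiss}). Consider finite rooted trees in $G\cup\cH$ whose vertices are coloured black or white, and in which every edge with a white end belongs to $G$. A black vertex $v$ has weight $(e^2\Lambda)^{-1}\exp(-\deg_{\cH}(v)/\Lambda)$, a white vertex has weight $(e^2d)^{-1}$, and the weight of a tree is the product of the weights of its vertices.

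Given $D\ni x$, choose a set $S$ which realises $\ell(D)$, colour $D$ black and $S$ white, and choose a spanning tree as above with root $x$. By \eqref{eq:weight}, its weight is at least $z^{|D|}\EE F(D)$. Different sets $D$ give different coloured trees.

We claim that the trees of height at most $n$ with a given root have total weight at most $1/\Lambda$ if the root is black, and at most $1/d$ if it is white. This is clear for $n=0$. If it holds for $n$, we decompose a tree of height at most $n+1$ at its root $v$ and ignore that the subtrees have to be disjoint. For a black root, the total weight is then at most
\[
\frac{e^{-\deg_{\cH}(v)/\Lambda}}{e^2\Lambda}\Big(1+\frac1\Lambda\Big)^{\deg_{\cH}(v)+d}\Big(1+\frac1d\Big)^d\leq\frac1\Lambda ,
\]
and for a white root it is at most $(e^2d)^{-1}(1+1/\Lambda)^d(1+1/d)^d\leq1/d$. This proves the claim and \eqref{eq:rooted-sum}.

\medskip
\noindent\textsc{Step 3: Following the orbit.} On $\{L(o)\geq k\}$, let $D_1,\ldots,D_p$ be the components of the subgraph of $\cH\cup\cC_{2T}$ induced on $O_k$, in the order in which the orbit first visits them. Let $n_i$ be the least index with $x_{n_i}\in D_i$, so that $0=n_1<\cdots<n_p<k$, and let $g_i$ be the restriction of $\phi$ to $D_i$. Different components have no contact. Hence $M_{(T,2T]}(O_k)=\sum_iM_{(T,2T]}(D_i)$, and moreover $\iota=\sum_i(q(D_i)-1)$. The exponential in the statement is therefore equal to $F(D_1)\cdots F(D_p)$.

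For a set $D$ and a map $g:D\to V$, put $w(D,g):=z^{|D|}\,\EE[F(D);\,\phi|_D=g]$. We split the expectation according to the values of the pairs $(D_i,g_i)$ and apply Lemma \ref{lem:independence}(ii). This gives
\[
z^k\,\EE\left[F(D_1)\cdots F(D_p);\,L(o)\geq k\right]\leq\sum_{p}\ \sum_{0=n_1<\cdots<n_p<k}\ \sum_{(D_i,g_i)_{i\leq p}}\ \prod_{i=1}^pw(D_i,g_i),
\]
where the last sum runs over the sequences which can occur with the given indices $n_i$. In such a sequence, the points $x_0,\ldots,x_{n_i-1}$ all lie in $D_1\cup\cdots\cup D_{i-1}$. Thus $x_{n_i}$ is determined by $n_i$ and the preceding pairs, and $D_i$ has to contain this point. By \eqref{eq:rooted-sum}, the sum of $w(D_i,g_i)$ over all choices of the $i$-th pair is at most one. Summing for $i=p,\ldots,1$ in turn shows that the last sum is at most one. There are $2^{k-1}$ choices for $p$ and the indices, so the expectation is at most $(2/z)^k=(4e^2\Lambda)^k\leq(C\Lambda)^k$.
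\end{proof}

We now take $t=2rT$, for an integer $r\geq1$, and divide $(0,t]$ into $r$ windows of length $2T$. For $\phi=\sigma\pi_t$ and $1\leq j\leq r$, set
\[
I_j:=\big((2j-1)T,\,2jT\big],\qquad \iota_j:=\comp(\cC_{2(j-1)T},O_k)-\comp(\cC_{2jT},O_k).
\]
So $I_j$ is the second half of the $j$-th window, and $\iota_j$ counts the mergers of components in this window. As the contact graphs increase with time,
\begin{equation}\label{eq:budget}
\iota_j\geq0\quad\text{and}\quad\iota_1+\cdots+\iota_r\leq k .
\end{equation}
Hence most windows have few mergers. The main result of this section says that such windows carry little contact.

\begin{theorem}\label{theo:sparse}
Let $0<\epsilon\leq1$, $\delta:=\theta\epsilon/(2C)$ and $r\geq1$. There is $T_0=T_0(d,\lambda,\epsilon,r)$ such that, for all $T\geq T_0$, all $\sigma$ and $o$, and all $1\leq k\leq e^{-2\lambda T}|V|$,
\[
\PP\left(L(o)\geq k\text{, and for some $j\leq r$ both }\iota_j\leq\delta k\text{ and }M_{I_j}(O_k)\geq\epsilon kT\right)\leq e^{-\theta\epsilon kT/4}.
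\]
\end{theorem}

\begin{proof}
Assume that $T\geq1$ and set $\Lambda:=13d^3t$. Fix $j$, put $u:=2(j-1)T$, and condition on all links outside the window $(u,u+2T]$. We have
\begin{equation}\label{eq:conjugation}
\pi_u\phi\pi_u^{-1}=\sigma'\pi_{u,u+2T},\qquad\text{where }\sigma':=\pi_u\,\sigma\,\pi_{u+2T,t}.
\end{equation}
The permutation $\sigma'$, the vertex $\pi_u(o)$ and the image $\cH$ of $\cC_u$ under $\pi_u$ are fixed by the conditioning. We apply Proposition \ref{prop:window} with these data to the links in the window. The first $k$ points of the orbit of $\pi_u(o)$ form the set $\pi_u(O_k)$, and the quantities $\iota$ and $M_{(T,2T]}$ of the proposition become $\iota_j$ and $M_{I_j}(O_k)$. Furthermore, $\deg_{\cH}(\pi_u(x))\leq\deg_{\cC_t}(x)$. So on the event
\[
\Big\{L(o)\geq k,\ \ \iota_j\leq\delta k,\ \ M_{I_j}(O_k)\geq\epsilon kT,\ \ \sum_{x\in O_k}\deg_{\cC_t}(x)\leq\Lambda k\Big\},
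\]
the exponential in the proposition is at least $\exp(\theta\epsilon kT/2-k)$. This event therefore has probability at most $(eC\Lambda)^ke^{-\theta\epsilon kT/2}$. By Lemma \ref{lem:degree} and a union bound over $j$, the probability in the statement is at most
\[ e^{-2rkT}+r\left(26eCd^3rT\right)^ke^{-\theta\epsilon kT/2}. \]
For $T$ large, this is at most $e^{-\theta\epsilon kT/4}$ for every $k\geq1$.
\end{proof}

\section{Amenability and infinite cycles}

The estimates of the last two sections now combine to the following criterion.

\begin{theorem}\label{theo:main}
Let $G$ be infinite. Then the following assertions are equivalent.
\begin{enumerate}
\item $G$ is non-amenable.
\item There are $c,t_0>0$ such that, for all $t\geq t_0$, all $\sigma$ and $o$, all $k\geq1$ and all finite $Y\subset V$,
\begin{equation}\label{eq:main}
\PP\left(L(o)\geq k,\ \phi^k(o)\in Y\right)\leq\sqrt{|Y|}\,e^{-ckt}.
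\end{equation}
\item For some $t>0$, we have $\limsup_{k\to\infty}\sup_{\sigma,o}\PP(L(o)=k)^{1/k}<1$.
\end{enumerate}
If $\lambda(G)\geq\lambda>0$, then $c$ and $t_0$ can be chosen to depend on $d$ and $\lambda$ only.
\end{theorem}

\begin{proof}
\textsc{Step 1: (i) $\Rightarrow$ (ii).} We may assume that $Y\neq\emptyset$. Set $\epsilon:=\min\{1,\lambda/(2\log(1+d))\}$, let $\delta$ be given by Theorem \ref{theo:sparse}, and put $r:=\lceil1/\delta\rceil$ and $T:=t/(2r)$. Assume that $T\geq T_0$. By \eqref{eq:budget}, there always is an index $j$ with $\iota_j\leq\delta k$. Hence, by Theorem \ref{theo:sparse}, the left hand side of \eqref{eq:main} is at most
\[
e^{-\theta\epsilon kT/4}+\sum_{j=1}^r\PP\left(L(o)\geq k,\ \phi^k(o)\in Y,\ M_{I_j}(O_k)<\epsilon kT\right).
\]
Fix $j$, put $v:=(2j-1)T$ and condition on all links outside $I_j$. As in \eqref{eq:conjugation}, $\pi_v\phi\pi_v^{-1}$ is the product of a fixed permutation and $\pi_{v,v+T}$. Proposition \ref{prop:kesten}, applied to the vertex $\pi_v(o)$ and the set $\pi_v(Y)$, bounds the $j$-th summand by
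\[
(1+d)^{\epsilon kT}\sqrt{|Y|}\left((1+d)e^{-\lambda T}\right)^k\leq\sqrt{|Y|}\left((1+d)e^{-\lambda T/2}\right)^k .
\]
As $\theta\epsilon\leq\lambda$, this proves \eqref{eq:main} with $c:=\theta\epsilon/(16r)$, for all $t$ larger than a constant which depends on $d$ and $\lambda$.

\medskip
\noindent\textsc{Step 2: (ii) $\Rightarrow$ (iii).} For $Y=\{o\}$, the event in \eqref{eq:main} is $\{L(o)=k\}$.

\medskip
\noindent\textsc{Step 3: (iii) $\Rightarrow$ (i).} Suppose that $G$ is amenable, and let $t,\eta>0$. Choose a finite set $F\ni o$ with $|\partial F|\leq\eta k$, where $k:=|F|$. Since $\partial F\neq\emptyset$, we have $k\geq1/\eta$. With probability at least $e^{-\eta kt}$, no link falls on $\partial F$ up to time $t$, and then $\pi_t(F)=F$. Let $\sigma$ be a uniformly distributed permutation of $F$, independent of $\omega$ and extended by the identity. On the above event, the restriction of $\sigma\pi_t$ to $F$ is uniform, so it is a single cycle with probability $1/k$. Hence some fixed $\sigma$ satisfies $\PP(L(o)=k)\geq e^{-\eta kt}/k$. Letting $\eta\to0$ shows that the upper limit in (iii) is equal to one for every $t$.
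\end{proof}

\begin{corollary}\label{cor:cycles}
Let $G$ be infinite and non-amenable. There are $c',t_1>0$, depending only on $d$ and $\lambda(G)$, such that the following holds for all $t\geq t_1$ and all $\sigma$ and $o$.
\begin{enumerate}
\item $\PP(L(o)<\infty)\leq2e^{-c't}$.
\item Almost surely on $\{L(o)=\infty\}$, we have $\liminf_{k\to\infty}\dist(o,\phi^k(o))/k\geq c't$.
\item Almost surely, $\phi$ has infinitely many infinite cycles.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $c,t_0$ be given by Theorem \ref{theo:main}. Set $c':=c/\log(1+d)\leq c$, and choose $t_1\geq t_0$ with $e^{-ct_1}\leq1/8$. Summing $\PP(L(o)=k)\leq e^{-ckt}$ over $k$ gives $\PP(L(o)<\infty)\leq2e^{-ct}$, which proves (i). The ball of radius $c'kt$ around $o$ has at most $(1+d)^{c'kt}=e^{ckt}$ elements. So (ii) follows from \eqref{eq:main} and the Borel--Cantelli lemma.

For (iii), let $Y$ be a set of $m$ vertices, and let $Z$ be the number of those which lie on infinite cycles. Since $\EE[m-Z]\leq m/4$, we have $\PP(Z<m/2)\leq1/2$. Let $\Pi$ be the number of pairs $(x,i)$ with $x\in Y$, $i\geq0$, $L(x)=\infty$ and $\phi^i(x)\in Y$. By \eqref{eq:main},
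\[ \EE\,\Pi\leq m\sum_{i\geq0}\min\{1,\sqrt m\,e^{-cit}\}=O(m\log m). \]
If there are at most $q$ infinite cycles, where $q\geq1$, then $\Pi\geq Z^2/(2q)$ by the Cauchy--Schwarz inequality. So this event has probability at most $1/2+O(q\log m/m)$. Letting $m\to\infty$ and then $q\to\infty$, we see that there are infinitely many infinite cycles with probability at least $1/2$.

Finally, adding or deleting one link multiplies $\phi$ by a transposition, which affects at most two cycles. The event in (iii) is therefore unaffected by the links on any finite set of edges, and Kolmogorov's zero-one law applies.
\end{proof}

\begin{remark}
The supremum over $\sigma$ cannot be omitted from Theorem \ref{theo:main}(iii). Indeed, a cycle of $\pi_t$ lies in one cluster of the edges whose clocks have rung. On the amenable graph $\Z$, its length therefore has an exponential tail for every $t$. Also, the decay in $t$ in Corollary \ref{cor:cycles}(i) is of the right order, since $\PP(\pi_t(o)=o)\geq e^{-dt}$.
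\end{remark}

\section{Applications to expanders}

On a finite graph, every orbit returns and Proposition \ref{prop:kesten} is not available. We replace it by the observation that a link between two different cycles merges them. This is the basis of the analysis of the complete graph in \cite{Schramm,Berestycki}, and it was combined with isoperimetric estimates in \cite{KMU,AKM,Poudevigne}. Here, we compare the rate of merging with the number of links inside short pieces of an orbit, which is small by Theorem \ref{theo:sparse}.

\begin{theorem}\label{theo:expander}
For each $\eta>0$, there are $\alpha,t_0>0$, depending only on $d$, $\lambda$ and $\eta$, with the following property. If $G$ has $n<\infty$ vertices and $\lambda(G)\geq\lambda$, then, for all $t\geq t_0$ and all $\sigma$,
\[ \EE\,\big|\{x\in V:L(x)\leq\alpha n\}\big|\leq\eta n . \]
\end{theorem}

\begin{proof}
Set $\epsilon:=\min\{1,\eta\lambda/16\}$ and let $\delta$ be given by Theorem \ref{theo:sparse}. Choose first $r$ and then $T\geq\max\{1,T_0\}$ so large that
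\[
\gamma:=\frac1{\delta r}+\sum_{i\geq1}e^{-\theta\epsilon iT/4}\qquad\text{satisfies}\qquad d\sqrt{2\gamma}\leq\frac{\eta\lambda}{16}.
\]
Put $t_0:=2rT$ and $\alpha:=e^{-2\lambda T}/2$. By conditioning on the links after time $t_0$ and replacing $\sigma$ by $\sigma\pi_{t_0,t}$, we may assume that $t=t_0$. Let $m:=\lfloor\alpha n\rfloor$, which we may assume to be positive, and let $Z$ be the number of vertices with $L(x)\leq m$. For $o\in V$, define
\[ A(o):=\{\phi^i(o):0\leq i<2m\}. \]
Thus $A(o)$ is the set $O_k$ for $k=\min\{2m,L(o)\}\leq e^{-2\lambda T}n$.

\medskip
\noindent\textsc{Step 1: Short cycles produce merging links.} Call a link $(e,s)$ \emph{merging} if, after deleting it, the two strands which are at the ends of $e$ at time $s$ belong to different cycles, at least one of which has length at most $m$. Let $\cN_j$ be the number of merging links with $s\in I_j$. By the Mecke formula (\cite[Theorem 4.1]{LastPenrose}), $\EE\cN_j$ is the integral over $s\in I_j$ of the expected number of edges whose two strands at time $s$ belong to different cycles of $\phi$, at least one of length at most $m$.

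If $F$ is a cycle with $|F|\leq m\leq n/2$, then the definition of $\lambda(G)$ gives
\[ |\partial\pi_s(F)|\geq\lambda|F|(1-|F|/n)\geq\lambda|F|/2. \]
Each edge lies in the boundary of at most two of the sets $\pi_s(F)$. Therefore,
\begin{equation}\label{eq:lower}
\EE\cN_j\geq\lambda T\,\EE Z/4 .
\end{equation}

\noindent\textsc{Step 2: Merging links lie inside short pieces of an orbit.} Consider a merging link which is crossed by the strands of $x$ and $y$, and let $\psi$ be the permutation obtained instead of $\phi$ when this link is deleted. Then $\phi$ is $\psi$ preceded by the transposition of $x$ and $y$. We may assume that the $\psi$-cycle of $y$ has length $i\leq m$. As this cycle does not contain $x$, we have $\phi^i(x)=y$.

If $L(x)\leq2m$, then $A(o)$ is the whole cycle of $x$ for every $o$ on this cycle. If $L(x)>2m$, then $x,y\in A(o)$ for each of the at least $m$ vertices $o=\phi^{-p}(x)$ with $0\leq p<2m-i$. In both cases, $\sum_o\1_{\{x,y\in A(o)\}}/|A(o)|\geq1/2$. Hence
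\begin{equation}\label{eq:upper}
\cN_j\leq2\sum_{o\in V}U_j(o),\qquad\text{where }U_j(o):=\frac{N_{I_j}(A(o))}{|A(o)|}.
\end{equation}

\noindent\textsc{Step 3: There are few such links.} Call a pair $(o,j)$ \emph{exceptional} if $U_j(o)\geq\epsilon T$. Fix $o$ and apply Theorem \ref{theo:sparse} for all $k\leq2m$. Outside an event of probability at most $\sum_{i\geq1}e^{-\theta\epsilon iT/4}$, every exceptional pair $(o,j)$ satisfies $\iota_j>\delta k$ for $k=|A(o)|$. By \eqref{eq:budget}, this inequality holds for at most $1/\delta$ indices $j$. So the expected number of exceptional pairs is at most $\gamma nr$.

Let $J_j(x)$ be the number of jumps of the strand of $x$ during $I_j$. It is dominated by a Poisson variable of mean $dT\geq1$, so $\EE J_j(x)^2\leq2d^2T^2$. Moreover, $U_j(o)$ is at most the average of $J_j$ over $A(o)$, and $\sum_o\1_{\{x\in A(o)\}}/|A(o)|=1$ for every $x$. Jensen's inequality therefore gives $\sum_oU_j(o)^2\leq\sum_xJ_j(x)^2$. Applying the Cauchy--Schwarz inequality to the exceptional pairs, we obtain
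\[
\EE\sum_{j\leq r}\sum_{o\in V}U_j(o)\leq\epsilon Tnr+\sqrt{\gamma nr}\,\sqrt{2d^2T^2nr}=Tnr\big(\epsilon+d\sqrt{2\gamma}\big).
\]
Together with \eqref{eq:lower} and \eqref{eq:upper}, this shows that $\EE Z\leq8\lambda^{-1}(\epsilon+d\sqrt{2\gamma})\,n\leq\eta n$.
\end{proof}

\begin{remark}
A time of constant order is necessary. If $(d-1)(1-e^{-t})<1$, then the edges whose clocks have rung form a subcritical percolation, and all cycles of $\pi_t$ have length $O(\log n)$ with high probability.
\end{remark}

\section{Trees, lattices and finite graphs: relation to earlier results}

On trees, the proofs in \cite{Angel,Hammond1} rely on the fact that the walk which follows a cycle keeps entering branches it has never seen, and which are independent of its past. For trees of high degree, this structure even yields a sharp transition (\cite{Hammond2}). A general non-amenable graph may have one end and many short loops, and then no such branches exist. The estimates above use nothing about the graph beyond the two numbers $d$ and $\lambda$. On the other hand, they give a poor value of $t_0$ and say nothing about the nature of the transition.

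The theorem of Elboim and Sly (\cite{ElboimSly}) also controls the interactions of the walk with its own past, by an induction over scales. No such induction is needed here, because a set of $k$ particles on a non-amenable graph disperses in a time which does not depend on $k$. This fails on amenable graphs, and so does the conclusion of Theorem \ref{theo:main}(ii). In particular, our results do not cover amenable transient graphs such as $\Z^3$ and $\Z^4$. Nor do they cover the model weighted by the number of cycles, which represents the Heisenberg ferromagnet.

For finite graphs, Schramm determined the limit law of the long cycles on the complete graph (\cite{Schramm}). Long cycles were subsequently found on the hypercube (\cite{KMU}), on the Hamming graph (\cite{AKM}) and on random regular graphs (\cite{Poudevigne}). Theorem \ref{theo:expander} applies to every family of expanders of bounded degree, however small its spectral gap, and to every single time $t\geq t_0$. It does not identify the limit law of the cycle lengths, which one expects to be Poisson--Dirichlet as in \cite{Schramm}.

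\end{document}
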